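\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,array}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\Sn}{\mathbb S^{n-1}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\calA}{\mathcal A}
\newcommand{\calB}{\mathcal B}
\newcommand{\calD}{\mathcal D}
\newcommand{\calF}{\mathcal F}
\newcommand{\calG}{\mathcal G}
\newcommand{\fb}{\mathfrak b}
\newcommand{\tr}{\mathsf f}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{Threshold Scattering and the Sharp Rayleigh Inequality\\ for Large Hyperbolic Plates in Every Dimension}
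\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Om\subset\Hn$, $n\ge2$, be a bounded open set with the volume of a geodesic ball $B_R$, and let $\Gamma(\Om)$ be its fundamental tone as a clamped plate. We prove that for all large $R$
\[
 \Gamma(\Om)\ge\Gamma(B_R)+cR^{-3}\calA(\Om)^2,
\]
where $\calA$ is the Fraenkel asymmetry and $c>0$ depends only on $n$. Both exponents are optimal, and nothing is assumed about the regularity or topology of $\Om$. For large volumes in hyperbolic space this answers a question of Krist\'aly, who proved Rayleigh's inequality for small plates in dimensions two and three. The same inequality holds for the buckling load in every dimension, and for plates under tension or subcritical compression, with one exceptional value of the tension when $n=2$.

The proof reduces the plate problem to the sphere at infinity. Threshold scattering in the interior produces the operator $T$ with multiplier $\psi(\ell+\frac{n-1}2)-\psi(\frac{n-1}2)$, and a calibration replaces the boundary layer by a potential. Under the volume constraint the reduced problem is Beckner's logarithmic Sobolev inequality.
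\end{abstract}

\tableofcontents

\section{Introduction}

For a bounded open set $\Om$ in a Riemannian manifold and $\tau\in\mathbb R$, put
\[
 \Gamma_\tau(\Om)=\min\frac{\int(\Delta u)^2+\tau|\nabla u|^2}{\int u^2},
 \qquad
 \Lambda(\Om)=\min\frac{\int(\Delta u)^2}{\int|\nabla u|^2},
\]
with both minima over nonzero $u\in H^2_0(\Om)$. These are the fundamental tone of the clamped plate under tension $\tau$ and its buckling load. Rayleigh \cite{Ray} conjectured that the disk minimizes $\Gamma_0$ at fixed area, and P\'olya and Szeg\H o \cite{PS} conjectured the same for $\Lambda$. Szeg\H o \cite{Sz} proved both statements when the first eigenfunction has one sign, a property that fails in general. Talenti's two-ball rearrangement \cite{Ta} allows changes of sign. It led to the proofs of Rayleigh's conjecture in $\mathbb R^2$ and $\mathbb R^3$ by Nadirashvili \cite{Na} and Ashbaugh--Benguria \cite{AB}; see also Bucur--Laugesen \cite{BL}. Recent preprints of Suragan \cite{Su} and Dai--Sun--Zhang \cite{DSZ1} treat $\mathbb R^4$ and $\mathbb R^5$. The Euclidean buckling conjecture is treated for $n\le47$ in \cite{DSZ2}, and in the plane also in a preprint of Tang and Zhang.

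The closest earlier work is due to Krist\'aly. In \cite{K1} he proved Rayleigh's inequality in $\mathbb H^2$ and $\mathbb H^3$, and on Cartan--Hadamard manifolds of those dimensions, for plates of small volume. He noted that the volume restriction is inherent in the two-ball method, even in the model space. He left open whether the inequality holds for arbitrarily large domains and for $n\ge4$. On the sphere he later proved it for all plates when $n\le3$ and for large plates when $n\ge4$ \cite{K2}. We settle the hyperbolic problem for all sufficiently large volumes in every dimension.

Our starting point is an idea of Park \cite{Park}, who studied the membrane gap of large horoconvex domains. In a ball of large radius $R$, every angular sector has first eigenvalue $\frac{(n-1)^2}4+\pi^2R^{-2}+O(R^{-3})$. Park showed that the sectors separate through their zero-energy scattering lengths, which define an operator $T$ on $\Sn$, and that a bounded radial displacement of the boundary acts as a potential. We carry this reduction to fourth-order problems on arbitrary open sets, and we make it precise enough to yield an exact inequality at finite $R$.

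\begin{center}
\scriptsize
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{>{\raggedright\arraybackslash}p{.22\textwidth}>{\raggedright\arraybackslash}p{.24\textwidth}>{\raggedright\arraybackslash}p{.23\textwidth}>{\raggedright\arraybackslash}p{.19\textwidth}}
\hline
Work & Setting & Result & Role here\\
\hline
\cite{Na,AB,Su,DSZ1} & $\mathbb R^n$, $n\le5$ & Rayleigh inequality & flat model\\
\cite{DSZ2} & $\mathbb R^n$, $n\le47$ & buckling inequality & flat model\\
\cite{K1} & $\mathbb H^2$, $\mathbb H^3$, small volume & Rayleigh inequality & source of the question\\
\cite{Park} & large horoconvex membranes & effective operator & source of the method\\
\cite{Be,CLT} & $\Sn$ & log-Sobolev inequality and stability & solves the reduced problem\\
This paper & $\Hn$, all $n$, large volume & plate and buckling inequalities with sharp remainder & \\
\hline
\end{tabular}
\end{center}

Several other tools are classical. We use the Faber--Krahn and P\'olya--Szeg\H o inequalities in $\Hn$ \cite{Ba}, the IMS localization formula \cite{CFKS}, a multiplier identity of Rellich type \cite{Re}, and the exclusion of dichotomy in the manner of Lions \cite{Li}. Completing a square against a dual field, as in Section~\ref{sec:cal}, is the usual calibration device for free boundary problems.

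\subsection{Main results}

Throughout, $\alpha=(n-1)/2$ and $\Hn$ has curvature $-1$. For $|\Om|=|B_R|$ set
\[
 \calA(\Om)=\min_{y\in\Hn}\frac{|\Om\,\triangle\,B_R(y)|}{|B_R|}.
\]

\begin{theorem}[Rayleigh inequality for large plates]\label{thm:plate}
Let $n\ge2$ and $\tau\ge-\alpha^2$, with $(n,\tau)\ne(2,\frac12)$. There are $R_0,c>0$, depending only on $n$ and $\tau$, such that every bounded open $\Om\subset\Hn$ with $|\Om|=|B_R|$ and $R\ge R_0$ satisfies
\[
 \Gamma_\tau(\Om)\ge\Gamma_\tau(B_R)+cR^{-3}\calA(\Om)^2 .
\]
In particular, a minimizer of $\Gamma_\tau$ at this volume is a geodesic ball up to a null set.
\end{theorem}

\begin{theorem}[P\'olya--Szeg\H o inequality for large plates]\label{thm:buck}
Let $n\ge2$. There are $R_0,c>0$, depending only on $n$, such that for the same sets $\Om$,
\[
 \Lambda(\Om)\ge\Lambda(B_R)+cR^{-3}\calA(\Om)^2 .
\]
\end{theorem}

Let $\kappa=(2\alpha^2+\tau)^{1/2}$ in the first problem and $\kappa=\alpha$ in the second. Let $\psi$ be the digamma function and $\gamma_E$ Euler's constant.

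\begin{theorem}[The optimal values]\label{thm:value}
For large $R$ the minima in these two theorems are $\Gamma_\tau(B_R)=\lambda^2+\tau\lambda$ and $\Lambda(B_R)=\lambda$, where, with the corresponding $\kappa$,
\[
 \lambda=\alpha^2+\frac{\pi^2}{R^2}+\frac{2\pi^2}{R^3}\Bigl(\frac1\kappa+\gamma_E+\psi(\alpha)\Bigr)+o(R^{-3}).
\]
\end{theorem}

Thus large plates buckle at a compression close to $\alpha^2$, which explains the range of $\tau$. Two distant balls of equal volume show that the factor $R^{-3}$ cannot be improved. Neither can the power of $\calA$. Indeed, transport the eigenfunction of $B_R$ by a volume-preserving flow for time $\eps$. Its Rayleigh quotient is smooth in $\eps$ and minimal at $0$, so it grows by $O(\eps^2)$, while $\calA$ generically has order $\eps$.

The radius $R_0$ comes from a compactness argument and is not explicit. We prove nothing for smaller volumes. The pair $(n,\tau)=(2,\frac12)$ is excluded because our calibration degenerates there.

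\subsection{Outline of the proof}

\paragraph{1. Scattering at the antinode.}
We cut space along the sphere $r=\rho\approx R/2$ on which the radial wave has its crest. After rescaling, the Dirichlet-to-Neumann map of $B_\rho$ converges to $T$.

\paragraph{2. Reduction to finitely many modes.}
On a set that does not concentrate at a point of the sphere at infinity, the second-order part of the energy is coercive up to finitely many angular modes. This follows from the Faber--Krahn inequality by stretching the radial variable.

\paragraph{3. The boundary layer.}
A calibration shows that holes, tentacles and changes of sign near the boundary cannot lower the energy. A layer located at $r=R+X(\theta)$ with amplitude $\phi(\theta)$ has effective energy $\kappa^2\langle(T-X)\phi,\phi\rangle$ and relative volume $\int e^{2\alpha X}$.

\paragraph{4. The effective problem.}
Optimizing in $X$ gives the deficit in Beckner's inequality. Hence any set that is almost as good as the ball is close to a ball in measure.

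\paragraph{5. Exact optimality.}
Near the ball the same calibration gives the quadratic form of $T-1/\alpha$. This form is positive on harmonics of degree at least two. Degrees zero and one are removed by the choice of amplitude and center.

\subsection{Notation}

Polar coordinates $(r,\theta)$ are centered at a point $o$, and $d\theta$ has total mass one. Volume is normalized as $\sinh^{2\alpha}r\,dr\,d\theta$. Integrals of Liouville transforms, profiles and dual fields are taken against $dr\,d\theta$. Functions on $\Hn$ are real and compactly supported unless stated otherwise. Limits are taken as $k\to0$, equivalently $R\to\infty$. The positive constants $c,C$ may change from line to line.

\begin{center}
\begin{tabular}{>{$}l<{$} p{.7\textwidth}}
\hline
\hat w & the Liouville transform $(\sinh r)^\alpha w$\\
|D\hat w|^2 & $\hat w_r^2+\sinh^{-2}r\,|\nabla_\theta\hat w|^2$\\
\|\cdot\| & the $L^2$ norm on $\Hn$ or on $\Sn$\\
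\Pi_M & projection onto spherical harmonics of degree at most $M$\\
T & the multiplier $T_\ell=\psi(\ell+\alpha)-\psi(\alpha)=\sum_{0\le i<\ell}(i+\alpha)^{-1}$\\
t & the depth $R+X(\theta)-r$, for $X\in C^\infty(\Sn)$; $\partial_t=-\partial_r$\\
\gamma(t) & $\min(|t|,1)$\\
\hline
\end{tabular}
\end{center}

\section{Liouville transform and the plate profile}

\subsection{A common quadratic form}

For $k>0$ let $\lambda=\alpha^2+k^2$ and $L=-\Delta-\lambda$. Put $m=2\lambda+\tau$ for the vibration problem and $m=\lambda$ for buckling. Define
\[
 Q(u)=\int|\nabla u|^2-\lambda u^2,\qquad Q_0(u)=Q(u)+k^2\|u\|^2,\qquad E(u)=\|Lu\|^2+mQ(u).
\]
In the two cases,
\begin{equation}\label{eq:E}
 E(u)=\int(\Delta u)^2+\tau|\nabla u|^2-(\lambda^2+\tau\lambda)u^2
 \qquad\text{and}\qquad
 E(u)=\int(\Delta u)^2-\lambda|\nabla u|^2 .
\end{equation}
We have $m\ge\lambda$ and $m\to\kappa^2\ge\alpha^2$. Since $Q_0\ge0$, the forms for two values $k<k'$ satisfy
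\begin{equation}\label{eq:mono}
 E_k(u)\ge E_{k'}(u)+\alpha^2(k'^2-k^2)\|u\|^2 .
\end{equation}
With $\beta=\kappa-\alpha\ge0$, our hypotheses give
\begin{equation}\label{eq:beta}
 \kappa^2-2\beta=(\kappa-1)^2+n-2>0,\qquad \kappa^2-\beta^2-2\alpha\beta=\alpha^2>0 .
\end{equation}
On Liouville transforms, $L$ acts as $L_0-\sinh^{-2}r\,\Delta_\theta$, where
\[
 L_0=-\partial_r^2+W-k^2,\qquad W=\alpha(\alpha-1)\sinh^{-2}r .
\]
The part of $Q(w)$ coming from $\{r>r_0\}$ equals
$\int_{r>r_0}\bigl(|D\hat w|^2+(W-k^2)\hat w^2\bigr)+\alpha\coth r_0\,\|\hat w(r_0,\cdot)\|^2$.

\subsection{Scattering lengths and the antinode}

Let $s_\ell$ be the regular solution of $L_0s+\ell(\ell+n-2)\sinh^{-2}r\,s=0$, and let $y_\ell$ be the regular solution for $k=0$. The next lemma is the scattering calculation of \cite{Park}. A proof is given in Appendix~\ref{app}.

\begin{lemma}[Threshold phase]\label{lem:phase}
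One can normalize $y_\ell$ so that it is positive, is comparable to $r^{\ell+\alpha}$ near $0$, and satisfies $y_\ell=r+b_\ell+O(re^{-2r})$ at infinity, with $b_\ell=-\gamma_E-\psi(\ell+\alpha)$. Normalize $s_\ell/y_\ell\to1$ at $0$, and let $r_1=10\log(1/k)$. For fixed $\ell$ we have $s_\ell=(1+o(1))y_\ell$ on $(0,r_1]$, and on $[r_1,2\pi/k]$
\[
 s_\ell=k^{-1}\sin k(r+b_\ell)+o(1),\qquad s_\ell'=\cos k(r+b_\ell)+o(k).
\]
\end{lemma}

The lemma locates the first zero of $s_0$, and hence the first Dirichlet eigenvalue of a large ball. The Faber--Krahn inequality therefore takes the form
\begin{equation}\label{eq:FK}
 Q_0(w)\ge\frac{\pi^2}{(R'+b_0+o(1))^2}\|w\|^2
 \qquad\text{if } |\{w\ne0\}|\le|B_{R'}|,\quad R'\to\infty .
\end{equation}
The lemma also provides a radius $\rho=\pi/(2k)-b_0+o(1)$ with $s_0'(\rho)=0$. We have $ks_\ell(\rho)\to1$, and since $b_0-b_\ell=T_\ell$,
\begin{equation}\label{eq:DtN}
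 \frac{s_\ell'(\rho)}{s_\ell(\rho)}=k^2\bigl(T_\ell+o(1)\bigr).
\end{equation}
Define the \emph{amplitude} of $w$ by $\tr(w)=k\hat w(\rho,\cdot)\in L^2(\Sn)$. By \eqref{eq:FK}, $Q(w)\ge2k^2\|w\|^2$ on $H^1_0(B_\rho)$. So for $\phi\in H^{1/2}(\Sn)$ there is a unique $h_\phi\in H^1(B_\rho)$ with $Lh_\phi=0$ and amplitude $\phi$.

\begin{lemma}[High modes are small in the core]\label{lem:core}
There is $C$ such that, for each $M\ge1$ and all small $k$,
\[
 \int_{B_\rho}e^{-2r}h_\phi^2\le C\|\Pi_M\phi\|^2+(T_M+1)M^{-2}\|\phi\|^2 .
\]
\end{lemma}

\begin{proof}
Write $\hat h_\phi=k^{-1}\sum h_\ell(r)\phi_\ell$, where $\phi_\ell$ is the component of degree $\ell$ and $h_\ell=s_\ell/s_\ell(\rho)$. By Sturm comparison, $0\le h_{\ell+1}\le h_\ell$ on $(0,\rho]$, and $h_0\le Cky_0$. This bounds the modes $\ell\le M$. For the others we use the Wronskian identity
\[
 h_M'(\rho)-h_0'(\rho)=M(M+n-2)\int_0^\rho\frac{h_Mh_0}{\sinh^2r}\,dr\ge M^2\int_0^\rho e^{-2r}h_M^2\,dr
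\]
together with \eqref{eq:DtN}.
\end{proof}

\subsection{The radial plate}

Let $I>0$ be the regular solution of $L_0I+mI=0$. Since $m\ge\lambda$, the function $I/\sinh^\alpha r$ is nondecreasing. The Riccati equation gives $I'/I\to\kappa$ as $r\to\infty$ and $k\to0$. Call $(k,R)$ \emph{matched} if
\[
 s_0'(R)I(R)=s_0(R)I'(R)\qquad\text{and}\qquad |R-\pi/k+b_0-1/\kappa|\le1 .
\]
In this window $s_0'(R)-s_0(R)I'(R)/I(R)=\kappa(R+b_0-\pi/k)-1+o(1)$. By the intermediate value theorem, every small $k$ and every large $R$ belongs to a matched pair. All matched pairs satisfy
\begin{equation}\label{eq:match}
 \pi/k=R+b_0-1/\kappa+o(1),\qquad \rho=R/2+O(1).
\end{equation}
From now on $(k,R)$ is matched. Define $u_0$ by $\hat u_0=V$, where
\[
 V=s_0-s_0(R)\,I/I(R)\quad\text{for }r\le R,\qquad V=0\quad\text{for }r>R .
\]
Then $u_0\in H_0^2(B_R)$ solves $L(L+m)u_0=0$ in $B_R$, so $E(u_0)=0$. Since $s_0(R)\to-1/\kappa$, the differential equations give
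\begin{equation}\label{eq:model}
 V(R-t)\longrightarrow V_\infty(t)=t-\frac{1-e^{-\kappa t}}\kappa
 \qquad\text{in }C^3_{\rm loc}[0,\infty).
\end{equation}
We measure volume with the density
\[
 \mu(r)=V''(R)^2\Bigl(\frac{\sinh r}{\sinh R}\Bigr)^{2\alpha},\qquad \mu(A)=\int_A\mu\,dr\,d\theta .
\]
Thus $\mu(A)$ is proportional to $|A|$, $\mu(R-t)\to\kappa^2e^{-2\alpha t}$, and $\mu(B_R)\to\kappa^2/(2\alpha)$. The monotonicity of $I/\sinh^\alpha r$ gives
\begin{equation}\label{eq:tail}
 |V-s_0|+|L_0V|\le C\mu^{1/2}\quad\text{on }(0,R).
\end{equation}
For $r\ge1$ the same bound holds for the derivatives of these two functions of any fixed order.

The natural norm for the problem is
\[
 [w]^2=R^{-1}Q_0(w)+R^{-3}\|w\|^2 .
\]
The ground state representation gives $Q_0(w)\ge\int y_0^2\,|\partial_r(\hat w/y_0)|^2$. Integrating $\partial_r(\hat w/y_0)$ from $r$ to $\infty$ yields the first of the bounds
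\begin{equation}\label{eq:trace}
 \|\hat w(r,\cdot)\|^2\le Cr\,Q_0(w)\ \ (r\ge1),\qquad
 \|\tr(w)\|\le C[w],\qquad \|w\|_{H^1}\le CR^{3/2}[w],
\end{equation}
and the other two follow directly.

\section{A finite-rank G\aa rding inequality}

For $N\ge1$ put $\omega_N(t)=N/(N+e^{|t|})$. The first lemma says that a function with small support can spare almost all of its energy in the layer.

\begin{lemma}[Radial stretching]\label{lem:stretch}
Given $N$ and $K$, there is $\delta>0$ with the following property. For each $X$ and all large $R$, every $w\in H^1$ with $|\{w\ne0\}|\le\delta|B_R|$ satisfies
\[
 Q(w)\ge\int_{r>\rho}\omega_N(t)|D\hat w|^2+KR^{-3}\|w\|^2-e^{-cR}\|w\|_{H^1}^2 .
\]
\end{lemma}

\begin{proof}
Let $a(r,\theta)=0$ for $r\le\rho$, and let $a_r=Ne^{-|t|}$ for $r>\rho$. Then $0\le a\le2N$, $\nabla_\theta a$ is bounded, and $(1+a_r)^{-1}=1-\omega_N$ for $r>\rho$. Define $v$ by $\hat v(r+a,\theta)=\hat w(r,\theta)$. Then $\|v\|\ge\|w\|$ and $|\{v\ne0\}|\le C_N\delta|B_R|$. For small $\delta$, \eqref{eq:FK} and \eqref{eq:match} give $Q_0(v)\ge(k^2+KR^{-3})\|w\|^2$.

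We now compare $Q_0(v)$ with $Q_0(w)$. The contributions of $B_\rho$ agree. Outside $B_\rho$, the radial energy of $\hat v$ is $\int(1-\omega_N)\hat w_r^2$. The terms involving $W$ or $\nabla_\theta a$ are $O(e^{-cR})\|w\|_{H^1}^2$. The remaining angular energy is at most
\[
 \int(1+a_r)e^{-2a}\sinh^{-2}r\,|\nabla_\theta\hat w|^2 .
\]
Since $a_{rr}\le a_r$ for $r>\rho$, we have $1+a_r\le1+a+O(e^{-cR})\le(1+O(e^{-cR}))e^a$. Hence $(1+a_r)e^{-2a}\le1-\omega_N+O(e^{-cR})$. Therefore
\[
 Q_0(v)\le Q_0(w)-\int_{r>\rho}\omega_N|D\hat w|^2+e^{-cR}\|w\|_{H^1}^2 . \qedhere
\]
\end{proof}

\begin{definition}[Split sets]
A \emph{partition} is a finite family of smooth functions $\chi_i$ on the closed Poincar\'e ball centered at $o$, with $\sum\chi_i^2=1$. A set $A$ is \emph{$\delta$-split} by it if $|A\cap\supp\chi_i|\le\delta|B_R|$ for every $i$.
\end{definition}

\begin{proposition}[Coercivity up to finitely many modes]\label{prop:garding}
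Given $N$, there is $\delta_N>0$ with the following property. For each partition there are $M\ge1$ and $C$, independent of $X$, such that for each $X$ and all large $R$,
\begin{equation}\label{eq:garding}
 Q(w)+C\|\Pi_M\tr(w)\|^2\ge\int_{r>\rho}\omega_N(t)|D\hat w|^2+[w]^2
\end{equation}
whenever $w\in H^1$ vanishes almost everywhere outside a $\delta_N$-split set.
\end{proposition}

\begin{proof}
Let $2\delta_N$ be the constant of Lemma~\ref{lem:stretch} for the parameters $2N$ and $K=66$. Let $h$ equal $h_{\tr(w)}$ in $B_\rho$ and $w$ outside. Since $|B_\rho|=o(|B_R|)$, the lemma applies to each $\chi_ih$. We have $|\nabla\chi_i|\le Ce^{-r}$, and
\[
 Q(h)=\sum Q(\chi_ih)-\int\sum|\nabla\chi_i|^2h^2,\qquad \sum|D(\chi_i\hat h)|^2\ge|D\hat h|^2 .
\]
Summing over $i$ gives
\[
 Q(h)\ge\int_{r>\rho}\omega_{2N}|D\hat w|^2+66R^{-3}\|h\|^2-C\int_{B_\rho}e^{-2r}h^2-e^{-cR}\|h\|^2_{H^1}.
\]
Next, $Q(w)=Q(h)+Q(w-h)$. The last term is at least $2k^2\|w-h\|^2$, and hence at least $cR^{-2}\|w-h\|_{H^1}^2$. By Lemma~\ref{lem:core} and \eqref{eq:trace}, we can fix $M$ so that
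\[
 Q(w)\ge\int_{r>\rho}\omega_{2N}|D\hat w|^2+33R^{-3}\|w\|^2-C\|\Pi_M\tr(w)\|^2-[w]^2 .
\]
Since $k^2R^2<10$, we have $33R^{-3}\|w\|^2\ge3[w]^2-3R^{-1}Q(w)$. Move the last term to the left, divide by $1+3/R$, and use $\omega_{2N}\ge\frac{2N+2}{2N+1}\omega_N$.
\end{proof}

\section{Calibration of the boundary layer}\label{sec:cal}

\subsection{A Rellich identity}

Choose $\bar g\in C_c^\infty(\mathbb R)$ with $0\le\bar g\le1$, $\bar g=1$ on $[-t_0,t_0]$ and $|\bar g'|\le1/t_0$. For $0<\varsigma\le\varsigma_0$ put $g=(\beta+\varsigma)\bar g$. Also put
\[
 \varpi(t)=\alpha\beta\ \ \text{on }[0,t_0],\qquad
 \varpi(t)=8\kappa^2e^{-2\alpha t}\ \ \text{on }(t_0,R/4],\qquad \varpi=0\ \ \text{elsewhere}.
\]
We fix $\varsigma_0<\min(\alpha,1)$ small and $t_0$ large. By \eqref{eq:beta}, both $g^2-g'+2\varpi$ and $g'+2g$ then stay below a constant smaller than $\kappa^2$. Both are $O(e^{-|t|})$. Hence there are $N$ and $\eps_0>0$, independent of $\varsigma$, with
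\begin{equation}\label{eq:weights}
 \max\{g^2-g'+2\varpi,\ g'+2g\}\le\kappa^2\omega_N-\eps_0e^{-|t|}.
\end{equation}
This $N$ is fixed from now on. The number $\varsigma$ is chosen in Section~\ref{sec:local}. Constants $c,C$ do not depend on it, but the meaning of ``large $R$'' may.

Let $P=-L+g(t)\partial_t$, acting on Liouville transforms. Expand $\|P\hat u\|^2$ and integrate the cross term by parts. This gives
\begin{equation}\label{eq:rellich}
 E(u)=\|P\hat u\|^2+\fb(u),
\end{equation}
where
\begin{align*}
 \fb(w)=mQ(w)+\int\Bigl[&(g'-g^2)\hat w_t^2-(g'+2g\coth r)\frac{|\nabla_\theta\hat w|^2}{\sinh^2r}\\
 &+2g'\hat w_t\frac{\nabla_\theta X\cdot\nabla_\theta\hat w}{\sinh^2r}-2g(k^2-W)\hat w\hat w_t\Bigr].
\end{align*}

\begin{lemma}[The remainder form]\label{lem:rem}
In the setting of Proposition~\ref{prop:garding},
\[
 \fb(w)\ge2\int\varpi(t)\hat w_t^2+c[w]^2-C\|\Pi_M\tr(w)\|^2 .
\]
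\end{lemma}

\begin{proof}
We have $2k^2|\hat w\hat w_t|\le R^{-1/2}\hat w_t^2+k^4R^{1/2}\hat w^2$. So the last two terms of $\fb$, and the error from replacing $\coth r$ by $1$, are at most $o(1)\int_{\supp g}|D\hat w|^2+o(1)[w]^2$ in absolute value. Now apply \eqref{eq:garding}, \eqref{eq:weights} and $m\to\kappa^2$.
\end{proof}

Let $Z\in H^1$, let $q\in L^2_{\rm loc}$, and let $S$ be a bounded set. Define
\[
 \calF(v)=\int qP\hat v+\fb(Z,v).
\]
If $u\in H^2_0(\Om)$, then $P\hat u=0$ almost everywhere outside $\Om$. Hence $\|P\hat u\|^2\ge2\int qP\hat u-\int_\Om q^2$, and \eqref{eq:rellich} gives the \emph{calibration inequality}
\begin{equation}\label{eq:cal}
\begin{aligned}
 E(u)+\mu(\Om)-\mu(S)\ge{}&2\calF(u)-\Bigl(\int_Sq^2+\fb(Z)\Bigr)+\fb(u-Z)\\
 &+\int_{\Om\setminus S}(\mu-q^2)-\int_{S\setminus\Om}(\mu-q^2).
\end{aligned}
\end{equation}

\subsection{The dual field of the ball}

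In this subsection $X=0$. The radial part of $P$, its formal adjoint, and the radial operator of the form $\fb$ are
\begin{gather*}
 P_0F=-L_0F+gF_t,\qquad P_0^*F=-L_0F-(gF)_t,\\
 \calB F=mL_0F-\bigl((g'-g^2)F_t\bigr)_t+\bigl(g(k^2-W)\bigr)_tF .
\end{gather*}
They satisfy $P_0^*P_0+\calB=L_0(L_0+m)$. Let $p=P_0V$ on $(0,R]$. Extend $p$ to $r>R$ as the solution of $P_0^*p=0$ that makes $p$ of class $C^1$. Since $V$ is also $C^1$, no mass appears at $r=R$, and
\begin{equation}\label{eq:stat}
 P_0^*p+\calB V=0\quad\text{on }(0,\infty).
\end{equation}
Thus $\calF\equiv0$ for the pair $(Z,q)=(u_0,p)$. Beyond the support of $g$ we have $p''=(W-k^2)p$, so $|p|+|p'|\le C(1+|t|)$ for $t\le0$. Together with \eqref{eq:tail}, this gives $|p|\le C\mu^{1/2}$ everywhere.

\begin{lemma}[Pointwise inequalities]\label{lem:point}
For large $R$, the function $\Theta=\mu-p^2$ satisfies
\begin{align*}
 \Theta&\ge c\varsigma\,\gamma(t)\mu &&\text{for }r\ge R,\\
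 \Theta&\le\varpi V_t^2+e^{-cR}V^2-c\varsigma\,\gamma(t)\mu &&\text{for }r\le R .
\end{align*}
\end{lemma}

\begin{proof}
The normalization of $\mu$ gives $\Theta=0$ at $t=0$, and also $V_t=0$ there. By \eqref{eq:model}, the functions $p$, $\Theta$ and $V_t$ converge in $C^1$ on compact intervals on each side of $t=0$. So on $[-t_0,t_0]$ it suffices to prove the bounds for the limits, because the error is $o(1)|t|$.

For $0\le t\le t_0$ put $x=e^{-\kappa t}$. Then $V_\infty'=1-x$ and $p_\infty=\kappa x+(\beta+\varsigma)(1-x)$. Since $\alpha\le\kappa$,
\[
 1-x^{2\alpha/\kappa}=\frac{2\alpha}\kappa\int_x^1y^{2\alpha/\kappa-1}\,dy\ge\frac\alpha\kappa(1-x^2).
\]
Consequently
\begin{align*}
 \Theta_\infty=\kappa^2x^{2\alpha/\kappa}-p_\infty^2
 &\le\kappa^2-\alpha\kappa(1-x^2)-\bigl(\kappa x+\beta(1-x)\bigr)^2-2\varsigma\kappa x(1-x)\\
 &=\alpha\beta(1-x)^2-2\varsigma\kappa x(1-x),
\end{align*}
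which is the required bound.

For $t\le0$ the limit solves $p_\infty'=gp_\infty-\kappa^2$ with $p_\infty(0)=\kappa$. Thus $p_\infty'(0)=-\kappa(\alpha-\varsigma)<0$. On $[-t_0,0]$ we have $p_\infty''=gp_\infty'\le0$, so $0<p_\infty\le\kappa e^{(\alpha-\varsigma)|t|}$ there. This gives $\Theta_\infty\ge\kappa^2e^{2\alpha|t|}(1-e^{-2\varsigma|t|})$. For $t\le-t_0$ we have $0<p_\infty\le\kappa+\kappa^2|t|\le\frac\kappa2e^{\alpha|t|}$, as $t_0$ is large. Local convergence and the linear growth bound for $p$ then give $p^2\le\mu/2$ on this whole range.

For $t_0\le t\le R/4$, Lemma~\ref{lem:phase} gives $-s_0'\ge\cos(\pi/4)-o(1)$. By \eqref{eq:tail} and the choice of $t_0$, it follows that $V_t\ge\frac12$. Hence $\varpi V_t^2\ge\frac32\mu$. Finally, for $t\ge R/4$ we have $V\ge s_0\ge c\min(r^\alpha,1)$, so $2\mu\le e^{-cR}V^2$. In these two ranges we simply use $\Theta\le\mu$.
\end{proof}

Since $\mu(\{|t|<a\})\le Ca$ for $a\le1$, sets of bounded $\mu$-measure satisfy
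\begin{equation}\label{eq:bathtub}
 \mu(A)^2\le C\int_A\gamma(t)\,\mu .
\end{equation}
This also holds when $X$ is bounded, with $C$ depending on the bound.

\subsection{Test pairs and the operator $T$}

We need a second profile, which describes an infinitesimal displacement of the layer. For $1\le r\le R$ put
\[
 \zeta=V+V_t/\alpha,\qquad p_1=-L_0V-(L_0V)_t/\alpha+g\zeta_t .
\]
Since $W'=O(e^{-2r})$, on $[\rho,R)$ we have $p_1=P_0\zeta+O(e^{-cR})$ and $P_0^*p_1+\calB\zeta=O(e^{-cR})$. Note that $\zeta(R)=0$. Extend $\zeta$ by zero to $r>R$. Extend $p_1$ continuously as a solution of $P_0^*p_1=0$, choosing its slope at $R$ so that $P_0^*p_1+\calB\zeta$ has no Dirac mass there. This slope is bounded. By \eqref{eq:model},
\[
 p_1(R)\longrightarrow\kappa-\frac{\kappa^2}\alpha+(\beta+\varsigma)\frac\kappa\alpha=\frac{\kappa\varsigma}\alpha .
\]
With \eqref{eq:tail} and linear growth for $r>R$, this gives
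\begin{equation}\label{eq:p1}
 |p_1|\le C\bigl(\varsigma+o(1)+\gamma(t)\bigr)\mu^{1/2}\qquad(r\ge\rho).
\end{equation}

Let $\phi$ be a finite sum of spherical harmonics. We consider two cases:
\[
 \text{(a) } (F,q_0)=(V,p),\ \ X\text{ arbitrary},\ \ Y=X;\qquad
 \text{(b) } (F,q_0)=(\zeta,p_1),\ \ X=0,\ \ Y=1/\alpha .
\]
Put $\tilde\phi=\phi/(kF(\rho-X))$. This converges to $\phi$ uniformly, with bounded derivatives. The \emph{test pair} $(Z,q)$ is defined by
\[
 Z=h_\phi\ \text{ in }B_\rho,\qquad \hat Z=\tilde\phi\,F(r-X)\ \text{ for }r\ge\rho,\qquad
 q=\chi(r-\rho)\,\tilde\phi\,q_0(r-X).
\]
Here $\chi$ is a fixed smooth step, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. The function $Z$ vanishes outside $S=\{t>0\}$, and $\tr(Z)=\phi$. Also $\|Z\|_{H^1}=O(R^{3/2})$.

\begin{lemma}[Effective linear term]\label{lem:flux}
There are functions $\phi^R\to(T-Y)\phi$, converging uniformly, such that
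\[
 \calF(v)=m\langle\phi^R,\tr(v)\rangle+O(e^{-cR})\|v\|_{H^1}.
\]
Moreover
\[
 \int_Sq^2+\fb(Z)=m\langle(T-Y)\phi,\phi\rangle+o(1)
\]
in case \textup{(a)}. In case \textup{(b)} this holds with the additional error $O(\varsigma)\|\phi\|^2$. In that case, if $\phi=\Pi_M\phi$ with $M$ fixed, then $\phi^R=\Pi_M\phi^R$, and the errors in the two formulas are uniformly of first and second order in $\|\phi\|$, respectively.
\end{lemma}

\begin{proof}
The function $q$ is locally Lipschitz, so one integration by parts extends $\calF$ to $H^1$. On $r>\rho$, compare $P$ and $\fb$ with their radial versions, with coefficients evaluated at $r-X$. Each term in the difference contains $W$ or angular derivatives, and so carries a factor $O(e^{-r})$ against $\hat v$ or $D\hat v$. The profiles grow at most polynomially. These terms therefore contribute $O(e^{-cR})\|v\|_{H^1}$. So does the cutoff $\chi$, by \eqref{eq:tail}.

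For each $\theta$, integrate by parts on $(\rho,\infty)$, using \eqref{eq:stat} or its analogue for $(\zeta,p_1)$. In $B_\rho$ use $LZ=0$. Up to the same error, what remains is
\[
 m\int_{\Sn}\bigl(\hat Z_r(\rho-)-\hat Z_r(\rho+)\bigr)\hat v(\rho)\,d\theta=m\langle\phi^R,\tr(v)\rangle,
\]
where
\[
 \phi^R=\sum_\ell\frac{s_\ell'(\rho)}{k^2s_\ell(\rho)}\phi_\ell-\frac{F'(\rho-X)}{k^2F(\rho-X)}\phi .
\]
The sum converges to $T\phi$ by \eqref{eq:DtN}. Near $\rho$ we have $V''=-k^2V+O(e^{-cR})$, and $V'(\rho)=O(e^{-cR})$. Hence $V'(\rho-X)/V(\rho-X)=k^2(X+o(1))$. Since $\zeta=V-V'/\alpha$, we also get $\zeta'(\rho)/\zeta(\rho)=k^2(1/\alpha+o(1))$. This proves the first formula.

Now take $v=Z$. On $S\cap\{r>\rho\}$ we have $q=P\hat Z+O(e^{-cR})$. So $\calF(Z)$ equals $\int_Sq^2+\fb(Z)+O(e^{-cR})$ plus the boundary term $\int q\hat Z_t\,d\theta$ at $t=0$. The boundary term vanishes in case (a). In case (b) it is $O(\varsigma+o(1))\|\phi\|^2$ by \eqref{eq:p1}. The last assertion holds because the construction in case (b) is linear in $\phi$ and preserves degrees.
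\end{proof}

\section{The effective angular problem}

\begin{definition}[Critical sequences]
For a matched pair, let $\vartheta(k,R)$ be the infimum of $|\Om|/|B_R|$ over bounded open sets that carry a nonzero $u\in H_0^2(\Om)$ with $E(u)\le0$. Let $\vartheta_*$ be the lower limit of $\vartheta(k,R)$ as $k\to0$. A \emph{critical sequence} consists of matched pairs with $k\to0$, bounded open sets $\Om$, and nonzero $u\in H^2_0(\Om)$ such that
\[
 |\Om|/|B_R|\to\vartheta_*,\qquad E(u)\le o(R^{-3})\|u\|^2 .
\]
\end{definition}

Critical sequences exist by definition. The ball shows that $\vartheta_*\le1$. Since $E(u)\le0$ implies $Q(u)\le0$, \eqref{eq:FK} shows that $\vartheta_*>0$. We suppress the index of the sequence and pass to subsequences freely.

\begin{proposition}[Convergence to the ball]\label{prop:global}
We have $\vartheta_*=1$. Every critical sequence has a subsequence for which, after choosing the centers $o$ and multiplying $u$ by constants,
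\[
 \mu(\Om\triangle B_R)\to0,\qquad [u]\le C,\qquad \tr(u)\to1\ \text{ in }L^2,\qquad \int_{\Sn}\tr(u)\,\theta\,d\theta=0 .
\]
\end{proposition}

The proof occupies the rest of this section.

\subsection{Absence of concentration}

Normalize $\|u\|^2=R^3$. Then $Q(u)\le o(1)$, while $Q(u)\ge-C$ by \eqref{eq:FK}. Hence $\|Lu\|\le C$ and $1\le[u]\le C$.

\begin{lemma}[Uniform local bound]\label{lem:apriori}
We have $\int e^{-2d(y,\cdot)}(u^2+|\nabla u|^2)\le C$, uniformly in $y\in\Hn$.
\end{lemma}

\begin{proof}
Let $v$ be the Liouville transform of the symmetric decreasing rearrangement of $|u|$. It vanishes for $r\ge R+1$. Choose $k'$ with $\pi/k'=\pi/k+2+1/\kappa$, and let $s$ be the corresponding solution $s_0$. Then $s>0$ on $(0,R+1]$, and $s$ is comparable to $y_0$ on $(0,R/2]$. The ground state representation and the P\'olya--Szeg\H o inequality give
\[
 \int s^2\bigl((v/s)'\bigr)^2dr\le Q(u)+(k^2-k'^2)R^3\le C .
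\]
Since $\int v^2=R^3$, we have $|v/s|\le C$ at some point of $(R/4,R/2)$. Therefore
\[
 v(r)^2\le Cy_0(r)^2\Bigl(1+\int_r^\infty y_0^{-2}\Bigr)\le C(1+r)^2\qquad(r\le R/2).
\]
It follows that $\int e^{-2r}v^2\le C$, and the Hardy--Littlewood inequality bounds $\int e^{-2d(y,\cdot)}u^2$. The gradient bound follows by pairing $Lu$ with $e^{-2d(y,\cdot)}u$.
\end{proof}

Choose $o$ to minimize $y\mapsto\int_\Om d(y,\cdot)$, so that $\int_\Om\theta=0$. In the closed Poincar\'e ball centered at $o$, the normalized volume measures of the sets $\Om$ converge weakly to a probability measure $\nu$. This measure is carried by $\Sn$ and satisfies $\int\theta\,d\nu=0$.

\begin{lemma}[No atoms]\label{lem:atoms}
The measure $\nu$ has no atoms.
\end{lemma}

\begin{proof}
Suppose $\nu(\{\xi\})=\nu_0>0$. Since $\int\theta\,d\nu=0$, we have $\nu_0\le\frac12$. Use Fermi coordinates along the geodesic through $o$ that ends at $\xi$. Let $x$ be the coordinate along it and $\varrho$ the distance from it, so that $|\nabla x|=1/\cosh\varrho$ and $\Delta x=0$. Fix $x_0$ so that the closure of $\{x>x_0\}$ has $\nu$-measure less than $\frac23$. For large $H$, take functions $\chi_1(x),\chi_2(x)$ with $\chi_1^2+\chi_2^2=1$, supported in $\{x<x_0+H\}$ and $\{x>x_0\}$ respectively, with $|\chi_i'|+|\chi_i''|\le C/H$.

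Each $\chi_iu$ belongs to $H_0^2(\Om_i)$ for an open set $\Om_i$ with $|\Om_i|\le(1-\nu_0/3)\vartheta_*|B_R|$, once $R$ is large. Fix $\eps>0$ with $(1-\nu_0/3)e^{2\alpha\eps}<1$, and take a matched pair with $\pi/k'=\pi/k-\eps$. Its radius is $R-\eps+o(1)$. By the definition of $\vartheta_*$, the form $E_{k'}$ is nonnegative on $H^2_0(\Om_i)$. So \eqref{eq:mono} gives
\[
 E(\chi_1u)+E(\chi_2u)\ge c\eps R^{-3}\|u\|^2=c\eps ,
\]
with a constant independent of $H$.

On the other hand, $|\nabla\chi_i|^2+|\Delta\chi_i|^2\le CH^{-2}\cosh^{-2}\varrho$ on the slab $x_0<x<x_0+H$. On this slab, $\cosh^{-2}\varrho\le C\sum_je^{-2d(y_j,\cdot)}$ for $O(H)$ points $y_j$ of the geodesic. By Lemma~\ref{lem:apriori}, both $\int|\nabla\chi_i|^2u^2$ and $\|L(\chi_iu)-\chi_iLu\|^2$ are $O(1/H)$. Hence
\[
 E(\chi_1u)+E(\chi_2u)\le E(u)+CH^{-1/2}\le o(1)+CH^{-1/2},
\]
a contradiction for large $H$.
\end{proof}

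\subsection{The limiting inequality}

By Lemma~\ref{lem:atoms}, some partition makes the sets $\Om$ $\delta_N$-split. Then \eqref{eq:garding} gives $1\le[u]^2\le o(1)+C\|\Pi_M\tr(u)\|^2$. By \eqref{eq:trace}, $\tr(u)$ converges weakly to some $f$, and $f\ne0$. We multiply $u$ by a fixed constant so that $\|f\|=1$.

Now fix a partition whose supports all have measure less than $\delta_N/4$ for both $\nu$ and $f^2d\theta$. Let $\phi$ be a finite sum of harmonics, let $\eta>0$, and put
\[
 X=\frac1{2\alpha}\log(\phi^2+\eta^2),\qquad S=\{r<R+X\}.
\]
We also allow $\eta=0$ when $\phi$ has no zeros. The volume measure of $S$, divided by $|B_R|$, converges weakly to $(\phi^2+\eta^2)d\theta$. So if $\|\phi-f\|$ and $\eta$ are below a fixed threshold, this one partition makes $\Om\cup S$ $\delta_N$-split for large $R$. Let $(Z,q)$ be the test pair of case (a), and put
\[
 \calG=\int_{(\Om\triangle S)\cap\{t\le R/4\}}\phi^2\,\gamma(t)\,\mu(R-t).
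\]

\begin{lemma}[Effective inequality]\label{lem:eff}
For such $\phi$ and $\eta$, with $c,C$ independent of both,
\begin{equation}\label{eq:eff}
 c\limsup\bigl([u-Z]^2+\varsigma\calG\bigr)+\langle(T-X)\phi,2f-\phi\rangle
 \le\frac{\vartheta_*-\|\phi\|^2}{2\alpha}+C\|f-\phi\|^2+C\eta^2 .
\end{equation}
\end{lemma}

\begin{proof}
We apply \eqref{eq:cal}. The upper limit of its left side is at most $\kappa^2(\vartheta_*-\|\phi\|^2)/(2\alpha)$. By Lemma~\ref{lem:flux}, the first two terms on the right converge to $\kappa^2\langle(T-X)\phi,2f-\phi\rangle$.

Let $w=u-Z$. For $t\le R/4$ we have $\mu(r)=(e^{2\alpha X}+o(1))\mu(R-t)$, and therefore
\[
 \mu(r)-q^2=\tilde\phi^2\,\Theta(R-t)+(\eta^2+o(1))\,\mu(R-t).
\]
The region $t>R/4$ has $\mu$-measure $o(1)$. Almost everywhere on $S\setminus\Om$ we have $\hat w_t=-\hat Z_t$. So Lemma~\ref{lem:point} shows that the last line of \eqref{eq:cal} is at least
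\[
 c\varsigma\calG-\int\varpi\hat w_t^2-C\eta^2-o(1).
\]
Lemma~\ref{lem:rem} applies to $w$ and absorbs the integral. Its constants $M$ and $C$ depend only on the partition. Finally, $\|\Pi_M\tr(w)\|\to\|\Pi_M(f-\phi)\|\le\|f-\phi\|$.
\end{proof}

\subsection{Beckner's inequality}

Define
\[
 \calD(\phi)=\langle T\phi,\phi\rangle-\frac1{2\alpha}\int_{\Sn}\phi^2\log\frac{\phi^2}{\|\phi\|^2}\,d\theta,
 \qquad
 \mathcal M=\{a(1-\xi\cdot\theta)^{-\alpha}:a\in\mathbb R,\ |\xi|<1\}.
\]
We use the following theorem. For every $n\ge2$, the functional $\calD$ vanishes on $\mathcal M$, and there is $c>0$ with
\begin{equation}\label{eq:beckner}
 \calD(\phi)\ge c\,\dist_{L^2}(\phi,\mathcal M)^2\qquad\text{for all }\phi\text{ in the form domain of }T .
\end{equation}
Nonnegativity and the equality cases are due to Beckner \cite{Be}, and the remainder term to Chen--Lu--Tang \cite{CLT}. In \cite{CLT} the first term is written as a multiple of $\iint|\phi(\theta)-\phi(\theta')|^2|\theta-\theta'|^{1-n}$. The Funk--Hecke formula converts this into the form above. The set $\mathcal M$ is closed in $L^2$, because $(1-\xi\cdot\theta)^{-\alpha}\notin L^2$ when $|\xi|=1$.

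We do not yet know that $f$ lies in the form domain of $T$. The next lemma gets around this. The constant $\alpha$ in it is essential.

\begin{lemma}[A logarithmic embedding]\label{lem:embed}
If $\phi$ is in the domain of $T$ and $\|\phi\|\le1$, then $\|\phi\log|\phi|\|\le\alpha\|T\phi\|+C$.
\end{lemma}

\begin{proof}
By Fatou's lemma we may assume that $\phi$ is a finite sum of harmonics. Let $\phi_s=\mathbf 1_{[0,s]}(T)\phi$. We have $T_\ell\ge\log(1+\ell/\alpha)$, and $\Pi_\ell$ has rank $O((1+\ell)^{2\alpha})$. Hence $\|\phi_s\|_\infty\le Ke^{\alpha s}$ for a constant $K\ge1$, and $(|\phi|-Ke^{\alpha s})_+\le|\phi-\phi_s|$. Square this inequality and integrate against $2s\,ds\,d\theta$. With $U=\alpha^{-1}\log_+(|\phi|/K)$, we obtain
\[
 \|T\phi\|^2\ge\int\phi^2\int_0^U2s\bigl(1-e^{-\alpha(U-s)}\bigr)^2ds\,d\theta\ge\int\phi^2\Bigl(U^2-\frac{4U}\alpha\Bigr)d\theta .
\]
So $\|\phi U\|\le\|T\phi\|+4/\alpha$. Conclude with $|\phi\log|\phi||\le\alpha U|\phi|+|\phi|\log K+1$.
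\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:global}]
\emph{Step 1: the amplitude is an optimizer.}
Put $\mathcal R(\phi)=T\phi-\alpha^{-1}\phi\log|\phi|$. Letting $\eta\to0$ in \eqref{eq:eff} gives
\begin{equation}\label{eq:eff0}
 \langle\mathcal R(\phi),2f-\phi\rangle\le\frac{\vartheta_*-\|\phi\|^2}{2\alpha}+C\|f-\phi\|^2
\end{equation}
for finite sums $\phi$ near $f$. This extends to all $\phi$ near $f$ in the domain of $T$ with $\|\phi\|\le1$. Indeed, Lemma~\ref{lem:embed} shows that $\mathcal R(\Pi_j\phi)\to\mathcal R(\phi)$ weakly in $L^2$.

Take $\phi=(1+\eps T)^{-1}f$. Then $f-\phi=\eps T\phi$, and $\phi\to f$ as $\eps\to0$. By Lemma~\ref{lem:embed},
\[
 \langle\mathcal R(\phi),f-\phi\rangle\ge\eps\|T\phi\|^2-\eps(\|T\phi\|+C)\|T\phi\|=-C\|f-\phi\| .
\]
Also $\langle\mathcal R(\phi),\phi\rangle=\calD(\phi)-\frac1{2\alpha}\|\phi\|^2\log\|\phi\|^2$. Thus \eqref{eq:eff0} yields
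\[
 \limsup_{\eps\to0}\calD(\phi)\le\frac{\vartheta_*-1}{2\alpha}\le0 .
\]
By \eqref{eq:beckner}, $\vartheta_*=1$ and $f\in\mathcal M$. After changing the sign of $u$ if necessary, $f$ is smooth and positive.

\emph{Step 2: the amplitude is constant.}
Apply \eqref{eq:eff} with $\phi=\Pi_jf$ and $\eta=0$, and let $j\to\infty$. The right side tends to $0$, and the inner product tends to $\calD(f)=0$. Hence $\limsup\calG\to0$, and \eqref{eq:bathtub} gives $\limsup\mu(\Om\triangle S)\to0$. It follows that $\nu=f^2d\theta$. The condition $\int\theta\,d\nu=0$ forces $\xi=0$ in the formula for $f$, so $f=1$.

Now use \eqref{eq:eff} with $\phi=1$ and $\eta=0$. We obtain $\mu(\Om\triangle B_R)\to0$ and $[u-Z]\to0$. By \eqref{eq:tail}, $Z$ differs from $u_0/(kV(\rho))$ by $O(e^{-cR})$ in $H^1$. Since $kV(\rho)\to1$, we conclude that $[u-u_0]\to0$.

\emph{Step 3: moving the center.}
For $d(o,y)\le1$ put $\mathcal I(y)=\int_{B_\rho(y)}u$. By \eqref{eq:trace} and \eqref{eq:tail},
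\[
 \int_{B_{\rho+1}}\bigl|u-s_0\sinh^{-\alpha}r\bigr|=o(Re^{\alpha\rho}),
\]
while $\int_{B_\rho}s_0\sinh^{-\alpha}r$ is comparable to $Re^{\alpha\rho}$. The function $s_0\sinh^{-\alpha}r$ is a multiple of the radial solution $\Phi_k$ of $L\Phi_k=0$ with $\Phi_k(o)=1$. The mean value property for this equation gives $\mathcal I(y)/\mathcal I(o)\to\Phi_0(y)$ uniformly, and $\mathcal I(o)>0$. The limit has a strict maximum at $o$. So $\mathcal I$ has a local maximum at a point $o'$ with $d(o,o')\to0$.

Use polar coordinates about $o'$. A Killing field with value $e$ at $o'$ has normal component $e\cdot\theta$ on $\partial B_\rho(o')$. Thus $\nabla\mathcal I(o')=0$ means that $\int\tr(u)\,\theta\,d\theta=0$ for the new center. The norm $[\cdot]$ does not depend on the center. So by \eqref{eq:trace} the new amplitude of $u-u_0$ tends to $0$. The new amplitude of the old function $u_0$ tends to $1$ uniformly, because $d(o,o')\to0$. For the same reason $\mu(B_R(o)\triangle B_R(o'))\to0$. The center $o'$ therefore has all the required properties.
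\end{proof}

\section{Coercivity near the ball}\label{sec:local}

Here $X=0$. Fix a partition whose supports meet $\Sn$ in sets of measure less than $\delta_N/2$. Let $M$ be the integer that Proposition~\ref{prop:garding} associates with it. It does not depend on $\varsigma$.

\begin{proposition}[Local coercivity]\label{prop:local}
Consider matched pairs with $k\to0$, bounded open sets with $|\Om|=|B_R|$, and $u\in H^2_0(\Om)$. Put $w=u-u_0$ and assume that
\[
 \mu(\Om\triangle B_R)\to0,\qquad \|\tr(w)\|\to0,\qquad \Pi_1\tr(w)=0 .
\]
Then $E(u)\ge c\,\mu(\Om\triangle B_R)^2$ for large $R$.
\end{proposition}

\begin{proof}
Write $B=B_R$ and $\calG=\int_{\Om\triangle B}\gamma(t)\mu$. Let $\phi=\Pi_M\tr(w)$. Let $(z,q_1)$ be the test pair of case (b) for $\phi$, with functional $\calF_1$. Put $v=w-z$, so that $\Pi_M\tr(v)=0$.

We apply \eqref{eq:cal} with $Z=u_0+z$, $q=p+q_1$ and $S=B$. By \eqref{eq:stat}, $\calF=\calF_1$. Since $E(u_0)=0$ and $P\hat u_0=p\mathbf 1_B$,
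\[
 \int_Bq^2+\fb(Z)=2\calF_1(u_0)+\int_Bq_1^2+\fb(z).
\]
Hence
\begin{equation}\label{eq:local}
 E(u)\ge\Bigl(2\calF_1(w)-\int_Bq_1^2-\fb(z)\Bigr)+\fb(v)+\int_{\Om\setminus B}(\mu-q^2)-\int_{B\setminus\Om}(\mu-q^2).
\end{equation}

The function $\phi$ contains only degrees $\ell\ge2$, and on these $T_\ell-1/\alpha\ge1/(\alpha+1)$. Also $\|w\|_{H^1}\le CR^{3/2}([v]+\|\phi\|)$. By Lemma~\ref{lem:flux}, the bracket in \eqref{eq:local} is at least
\[
 \Bigl(\frac{\kappa^2}{\alpha+1}-C\varsigma-o(1)\Bigr)\|\phi\|^2-o(1)[v]^2 .
\]
The set $\Om\cup B$ is $\delta_N$-split for large $R$. So Lemma~\ref{lem:rem} gives
\[
 \fb(v)\ge2\int\varpi\hat v_t^2+c[v]^2 .
\]

It remains to bound the last two integrals. By Lemma~\ref{lem:point}, with a constant $c_1$ independent of $\varsigma$,
\[
 \int_{\Om\setminus B}\Theta-\int_{B\setminus\Om}\Theta\ge c_1\varsigma\calG-\int_{B\setminus\Om}\bigl(\varpi V_t^2+e^{-cR}V^2\bigr).
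\]
Almost everywhere on $B\setminus\Om$ we have $V=-\hat v-\hat z$ and $V_t=-\hat v_t-\hat z_t$. Moreover $\varpi\hat z_t^2\le C\|\phi\|^2\mu$ and $\mu(B\setminus\Om)\to0$. So the last integral is at most
\[
 2\int\varpi\hat v_t^2+o(1)\bigl([v]^2+\|\phi\|^2\bigr).
\]
Finally, \eqref{eq:p1} and $|p|\le C\mu^{1/2}$ give $|q^2-p^2|\le C\|\phi\|(\varsigma+o(1)+\gamma(t))\mu$. Using \eqref{eq:bathtub} and $\|\phi\|\to0$, we get
\[
 \int_{\Om\triangle B}|q^2-p^2|\le C\varsigma\|\phi\|\calG^{1/2}+o(1)\calG\le\frac{c_1\varsigma}2\calG+C\varsigma\|\phi\|^2 .
\]

Adding these estimates gives
\[
 E(u)\ge\Bigl(\frac{\kappa^2}{\alpha+1}-C\varsigma-o(1)\Bigr)\|\phi\|^2+(c-o(1))[v]^2+\frac{c_1\varsigma}2\calG .
\]
The constant $C$ does not depend on $\varsigma$. Fix $\varsigma$ with $C\varsigma<\kappa^2/(\alpha+1)$, and apply \eqref{eq:bathtub}.
\end{proof}

\section{Optimality of geodesic balls}

\begin{proof}[Proof of Theorems~\ref{thm:plate}, \ref{thm:buck} and \ref{thm:value}]
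We claim that there are $R_0,c>0$ such that
\begin{equation}\label{eq:final}
 E(u)\ge cR^{-3}\calA(\Om)^2\|u\|^2
\end{equation}
whenever $(k,R)$ is matched, $R\ge R_0$, $|\Om|=|B_R|$ and $u\in H_0^2(\Om)$.

Otherwise there is a sequence with $R_j\to\infty$ and
\[
 E(u_j)<j^{-1}R_j^{-3}\calA(\Om_j)^2\|u_j\|^2 .
\]
Since $\vartheta_*=1$, this sequence is critical. Normalize a subsequence as in Proposition~\ref{prop:global}. Then multiply $u_j$ by factors tending to $1$ so that $\tr(u_j)$ has the same mean as $\tr(u_0)$. The hypotheses of Proposition~\ref{prop:local} now hold, so $E(u_j)\ge c\calA(\Om_j)^2$. As $R_j^{-3}\|u_j\|^2$ is bounded, this is a contradiction.

In the vibration problem, \eqref{eq:E} and \eqref{eq:final} give
\[
 \Gamma_\tau(\Om)\ge\lambda^2+\tau\lambda+cR^{-3}\calA(\Om)^2 .
\]
Since $E(u_0)=0$, we also have $\Gamma_\tau(B_R)=\lambda^2+\tau\lambda$.

In the buckling problem, let $u$ be a first eigenfunction of $\Om$. From $\|\nabla u\|^2\le\|u\|\|\Delta u\|$ we get $\|\nabla u\|^2\le\Lambda(\Om)\|u\|^2$. Hence
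\[
 \Lambda(\Om)-\lambda\ge\frac{cR^{-3}\calA(\Om)^2}{\Lambda(\Om)} .
\]
This gives the required bound if $\Lambda(\Om)\le\lambda+1$, and the bound is trivial otherwise. Again $E(u_0)=0$ gives $\Lambda(B_R)=\lambda$.

The expansion in Theorem~\ref{thm:value} follows from \eqref{eq:match}.
\end{proof}

\section*{Future directions}

An explicit value of $R_0$ would require a quantitative form of Lemma~\ref{lem:atoms}. This would be a first step toward the volumes not covered here. For higher powers of the Laplacian one expects the same effective operator, and the missing ingredient is an analogue of \eqref{eq:rellich} and Lemma~\ref{lem:point}. The Cartan--Hadamard version of Krist\'aly's question also remains open, since our argument uses the round sphere at infinity.

\appendix
\section{The threshold phase expansion}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:phase}]
Put $a=\ell+\alpha$. The equation for $y_\ell$ is $y''=a(a-1)\sinh^{-2}r\,y$. Its regular solution is a multiple of
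\[
 \tanh^a r\;{}_2F_1\bigl(\tfrac a2,\tfrac{a+1}2;a+\tfrac12;\tanh^2r\bigr).
\]
This function is positive and comparable to $r^a$ near $0$. By the logarithmic connection formula \cite[15.8.10]{DLMF}, it is a positive multiple of
\[
 r-\log2-\gamma_E-\tfrac12\psi(\tfrac a2)-\tfrac12\psi(\tfrac{a+1}2)+O(re^{-2r}).
\]
The duplication formula turns the constant term into $-\gamma_E-\psi(a)$, as in \cite[Lemma 3.2]{Park}. Integrating the equation gives $y_\ell'=1+O(re^{-2r})$.

Write $s_\ell=y_\ell z$. Then $(y_\ell^2z')'=-k^2y_\ell^2z$ and $z(0)=1$. Since $y_\ell^{-2}\int_0^ry_\ell^2\le Cr$, we have $z'=O(k^2r_1)$ and $z=1+O(k^2r_1^2)$ on $(0,r_1]$. Hence the Cauchy data of $s_\ell$ at $r_1$ differ from those of $k^{-1}\sin k(r+b_\ell)$ by $O(k^2r_1^3)$ in value and by $O(k^2r_1^2)$ in slope.

For $r\ge r_1$ the potential is $O(k^{20})$. Variation of constants on $[r_1,2\pi/k]$ then bounds the difference of the two functions by $O(kr_1^2)=o(1)$, and the difference of their derivatives by $O(k^2r_1^2)=o(k)$.
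\end{proof}

\end{document}
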